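\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\def\eps{{\varepsilon}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\cD{{\mathcal D}}
\def\ord{\operatorname{ord}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\begin{document}

\title[Lacunary series and expansions in algebraic bases]
{On lacunary series at algebraic points and expansions in algebraic bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\beta>1$ be an algebraic number, not necessarily Pisot or Salem.
We prove that, unless the $\beta$-expansion of an algebraic number is ultimately periodic,
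at least a constant times $(\log N)^2/\log\log N$ blocks of short period are needed to write
its first $N$ digits. The same method shows that the transcendence theorem of Corvaja and Zannier
on lacunary series remains true for exponents such as $\lfloor \exp(k^\gamma)\rfloor$, $\gamma>1/2$,
at every algebraic point. For Hadamard gaps of bounded ratio it gives the transcendence measure
$w_d=O(d\log 2d)$. The proofs are effective and do not use the Subspace Theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Since Liouville, it has been known that a series $\sum \alpha^{n_k}$, where $\alpha$ is algebraic and
$0<|\alpha|<1$, has a transcendental sum if its exponents increase very quickly.
How quickly they have to increase is a much harder question; see \cite{Bu07} and the
introduction of \cite{KOT}. When $1/\alpha$ is an integer, or more generally a Pisot or a Salem
number, it is enough that $\limsup n_{k+1}/n_k>1$, by \cite{Ad04}, or that
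$\limsup (\log n_k)/\log k$ be infinite, by \cite{BBCP,Ka16}.
These results rest on the fact that $1/\alpha$ is then large at a single place.
They do not apply to $\alpha=2/3$, for example. At an arbitrary algebraic point,
the reference result is \cite[Corollary 5]{CZ02}, a consequence of the $p$-adic Subspace Theorem.

In all that follows, $\Omega$ is $\C$ or $\C_p$, with its usual absolute value $|\cdot|$,
and $K$ is a number field contained in $\Omega$. We denote by $h$ the absolute logarithmic
Weil height, by $\alpha$ an element of $K$ with $0<|\alpha|<1$, and by $(n_k)_{k\ge1}$ a
strictly increasing sequence of positive integers. We are interested in the numbers
\beq\label{xi}
\xi=\sum_{k\ge1}a_k\alpha^{n_k},\qquad a_k\in K .
\eeq

\begin{theorem}[Corvaja and Zannier, 2002]\label{CZ}
If the $a_k$ are non-zero, $h(a_k)=o(n_k)$, and $\liminf n_{k+1}/n_k>1$, then $\xi$ is transcendental.
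\end{theorem}

In Theorem \ref{CZ}, the number of exponents up to $N$ is $O(\log N)$.
A similar threshold is met in the study of digital expansions.

\begin{definition}
Let $\beta>1$ be real and set $T(x)=\beta x-\lfloor\beta x\rfloor$. The $\beta$-expansion of
$\xi$ in $[0,1]$ is the word $x_1x_2\ldots$, where $x_j=\lfloor\beta T^{j-1}(\xi)\rfloor$.
Its number of digit changes up to $N$ is the number of $j\le N$ such that $x_j\ne x_{j+1}$.
\end{definition}

Assume that $\beta$ and $\xi$ are algebraic and that the expansion is not ultimately periodic.
Liouville's inequality gives at least a constant times $\log N$ digit changes up to $N$.
Quantitative forms of the Subspace Theorem give more for special bases. The next statement is
proved in \cite{BE08} for integer bases and in \cite{Bu09} in general.

\begin{theorem}[Bugeaud and Evertse, 2008; Bugeaud, 2009]\label{BE}
If, moreover, $\beta$ is a Pisot or a Salem number, then there are at least a constant times
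$(\log N)^{3/2}(\log\log N)^{-1/2}$ digit changes up to $N$, for every large $N$.
\end{theorem}

Kaneko \cite{Ka12} has much stronger bounds in integer bases, under arithmetical conditions on
the minimal polynomial of $\xi$.

Our aim is to go beyond Theorems \ref{CZ} and \ref{BE} without any condition on the conjugates
of the base. We begin with the series \eqref{xi}.

\begin{theorem}\label{main}
Assume that $h(a_k)=O(n_k^{\sigma})$ for some $\sigma$ with $0<\sigma<1$, and that the number
$\xi$ in \eqref{xi} is equal to at most finitely many of its partial sums.
If $\xi$ is algebraic, then
\beq\label{count}
{\rm Card}\{k: n_k\le N\}\ge c\,\frac{(\log N)^2}{\log\log N}
\eeq
for every large $N$. The positive constant $c$ is effectively computable in terms of
$K(\xi)$, $\alpha$ and $\sigma$.
\end{theorem}

\begin{corollary}\label{trans}
If $n_{k+1}-n_k$ tends to infinity and
$$
\limsup_{k\to+\infty}\frac{(\log n_k)^2}{k\log k}=+\infty,
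$$
then $\sum_{k\ge1}\alpha^{n_k}$ is transcendental for every complex or $p$-adic algebraic number
$\alpha$ with $0<|\alpha|<1$.
\end{corollary}

For instance, $\sum_{k\ge1}(2/3)^{\lfloor\exp(k^\gamma)\rfloor}$ is transcendental for every
$\gamma>1/2$, whereas Theorem \ref{CZ} requires $\gamma\ge1$.

Since the coefficients in Theorem \ref{main} may be large, runs of zeros can be replaced by
repetitions of longer words. We say that a finite word $U$ has period $p$ if $1\le p\le|U|$
and $U$ is a prefix of $VVV\ldots$, where $V$ is the prefix of $U$ of length $p$.

\begin{theorem}\label{digits}
Let $\beta>1$ and $\xi$ in $[0,1]$ be algebraic numbers, and assume that the $\beta$-expansion of
$\xi$ is not ultimately periodic. Write it as a concatenation $U_1U_2\ldots$ of non-empty finite
words and put $n_k=|U_1\ldots U_k|$. If, for some $\sigma$ with $0<\sigma<1$, the word $U_{k+1}$
has a period which is $O(n_k^\sigma)$, then \eqref{count} holds for every large $N$, with an
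effectively computable $c=c(\beta,\xi,\sigma)>0$.
In particular, the number of digit changes and the number of non-zero digits up to $N$ both exceed
a positive constant times $(\log N)^2/\log\log N$.
\end{theorem}

Thus the exponent $3/2$ of Theorem \ref{BE} can be replaced by any number less than $2$, and this
in every algebraic base. Theorem \ref{digits} applies, among others, to the expansion of $1$ in
base $3/2$.

Our last result is a quantitative form of Theorem \ref{CZ}.

\begin{definition}
For $d\ge1$, Mahler's exponent $w_d(\xi)$ is the supremum of the real numbers $w$ for which
$0<|F(\xi)|<H(F)^{-w}$ holds for infinitely many $F$ in $\Z[X]$ of degree at most $d$.
Here, $H(F)$ is the largest of the usual absolute values of the coefficients of $F$.
\end{definition}

\begin{theorem}\label{measure}
Assume that the $a_k$ are non-zero, that $h(a_k)=o(n_k)$, and that
$1<\rho\le n_{k+1}/n_k\le\rho'$ for every large $k$. Then the number $\xi$ in \eqref{xi} is
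transcendental and
$$
w_d(\xi)\le c\,d\log(2d),\quad d\ge1,
$$
where $c$ is effectively computable in terms of $K$, $\alpha$, $\rho$ and $\rho'$.
\end{theorem}

Since $w_d(\xi)\ge (d-1)/2$ for every transcendental number $\xi$, this is best possible up to a
factor $O(\log 2d)$. Transcendence measures derived from the Quantitative Subspace Theorem are given
in \cite{AB10} and, for lacunary series at algebraic points, in \cite{Ng}.
As far as we know, the bounds reached in that way grow faster than every power of $d$.

All these statements are deduced from one effective inequality. The height of a finite family
$(b_i)$ of elements of $K$ is, by definition, the height of the projective point $(1:b_1:b_2:\ldots)$,
and the height of a polynomial is that of the family of its coefficients.

\begin{proposition}\label{key}
There is an effectively computable $c_0\ge2$, depending only on $K$ and $\alpha$, with the following
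property. Let $d,S,n$ be positive integers. Let $G$ in $K[X]$ be monic and irreducible, of degree at
most $d$ and of height at most $n$. Let $0\le e_1\le\ldots\le e_S\le n^{3/2}$ be integers and let
$b_1,\ldots,b_S$ be a family of elements of $K$ whose height $H$ satisfies
\beq\label{hyp}
(c_0d)^{c_0S}\,(H+\sqrt n)\le n .
\eeq
Put $\omega_j=\sum_{i\le j}b_i\alpha^{e_i}$ for $0\le j\le S$. If $|\omega_S|\le1$ and none of
$\omega_0,\ldots,\omega_S$ is a root of $G$, then
$$
|G(\omega_S)|>\exp(-c_0\,dSn).
$$
\end{proposition}

The lower bound does not involve the exponents $e_i$, whereas Liouville's inequality would involve $de_S$.
The proof combines three classical ideas. Dirichlet's theorem turns $\omega_S$ into the value at
$\alpha^L$, with $L$ large, of a polynomial whose height is small compared with $L$; a reduction of
exponents of this kind is used in \cite{Bo93}. An auxiliary polynomial is then constructed as in
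the theory of $G$-functions \cite{Bo81}. Finally, a differential operator which annihilates a
polynomial with few terms provides the zero estimate, in the spirit of \cite{Sc87,Za08}.

Section \ref{sec:2} contains the lemmas on heights and the zero estimate.
Proposition \ref{key} is proved in Section \ref{sec:3}, and the theorems in Section \ref{sec:4}.
The limits of the method are discussed in Section \ref{sec:5}.

\section{Auxiliary lemmas}\label{sec:2}

\begin{notation}
We put $\delta=[K:\Q]$, $\lambda=-\log|\alpha|$ and $\eta=h(\alpha)+1$. The order of vanishing at $0$
of a polynomial $R(z)$ is denoted by $\ord R$, with $\ord 0=+\infty$. A truncation of a polynomial
$\sum f_mz^m$ is a polynomial of the form $\sum_{m<t}f_mz^m$, where $t\ge0$.
\end{notation}

We use the following standard facts, which can be found in \cite[Chapters 1 and 2]{BG}.

\smallskip
\noindent(H1) Every non-zero member $b$ of a family of height $H$ satisfies
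$e^{-\delta H}\le|b|\le e^{\delta H}$.

\smallskip
\noindent(H2) Consider families of heights $H_1,\ldots,H_r$, and polynomials with integer coefficients
in their members, of total degree at most $D_j$ in the members of the $j$-th family. If the sum of the
absolute values of the coefficients of each polynomial is at most $B$, then the family of their values
has height at most $D_1H_1+\ldots+D_rH_r+\log B$.

\smallskip
\noindent(H3) (Gelfond's inequality \cite[Theorem 1.6.13]{BG}.) If $P=aP_1\cdots P_r$, where $a\ne0$
is a constant and each polynomial $P_i$ has a coefficient equal to $1$, then
$h(P_1)+\ldots+h(P_r)$ is at most $h(P)$ plus the sum of the partial degrees of $P$.

\smallskip
\noindent(H4) (Siegel's lemma \cite[Corollary 2.9.9]{BG}.) A homogeneous linear system over $K$ in $u$
unknowns, with at most $u/2$ equations and whose coefficients form a family of height $H$, has a
solution with one coordinate equal to $1$ and of height at most $H+\log u+c_K$. Here, $c_K$ is
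effectively computable in terms of $K$.

\smallskip
At a very small point, the size of a polynomial of small height is governed by its first term.

\begin{lemma}\label{first}
Let $\zeta$ in $K$ satisfy $0<|\zeta|\le e^{-4}$ and let $R$ be a non-zero polynomial in $K[z]$ with
$4\delta h(R)\le-\log|\zeta|$. Then
$$
|\zeta|^{\ord R+1}\le|R(\zeta)|\le|\zeta|^{\ord R-1}.
$$
\end{lemma}

\begin{proof}
Put $u=|\zeta|$. By (H1), the absolute values of the non-zero coefficients of $R$ lie between
$u^{1/4}$ and $u^{-1/4}$. Hence $|R(\zeta)|\,u^{-\ord R}$ lies between $u^{1/4}-2u^{3/4}$ and
$2u^{-1/4}$. The first number is at least $u$ and the second one is at most $1/u$.
\end{proof}

In the zero estimate below, nothing is assumed about the degree of $f$.

\begin{lemma}\label{zero}
Let $S,M,E$ be positive integers and let $f$ in $K[z]$ have at most $S$ non-zero terms.
Let $Q$ be irreducible in $K[X,z]$, with $1\le\deg_XQ\le M$ and $\deg_zQ\le E$. If
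$$
\ord Q(f(z),z)>4SME,
$$
then $Q$ is a constant multiple of $X-g(z)$, where $g$ is a truncation of $f$.
\end{lemma}

\begin{proof}
Put $r=\deg_XQ$, $t=4SME+1$ and $\vartheta=z\,{\rm d}/{\rm d}z$. Subscripts $X$ and $z$ denote partial
derivatives. For $U$ in $K[X,z]$, set
$$
\cD U=zQ_XU_z-zQ_zU_X,\qquad \widetilde U=U(f(z),z).
$$
The chain rule gives $\widetilde{Q_X}\,\vartheta\widetilde U-\widetilde{\cD U}
=\widetilde{U_X}\,\vartheta\widetilde Q$. Since $\vartheta$ preserves the ideal $(z^t)$, which contains
$\widetilde Q$, we get
\beq\label{chain}
\widetilde{\cD U}\equiv\widetilde{Q_X}\,\vartheta\widetilde U\pmod{z^t}.
\eeq
Define $R_0=X$ and $R_{j+1}=Q_X\,\cD R_j-2jR_j\,\cD Q_X$. An induction based on \eqref{chain} shows that
\beq\label{Rj}
\widetilde{R_j}\equiv\widetilde{Q_X}^{\,2j}\,\vartheta^jf\pmod{z^t},\quad j\ge0.
\eeq
The operator $\cD$ increases the degree in $X$ by at most $r-1$ and the degree in $z$ by at most $E$.
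Thus $\deg_XR_j\le1+2j(r-1)$ and $\deg_zR_j\le2jE$.

Let $m_1,\ldots,m_s$, with $s\le S$, be the exponents which occur in $f$. Write
$$
\prod_{i=1}^s(\vartheta-m_i)=\sum_{j=0}^s\ell_j\vartheta^j,\qquad
R=\sum_{j=0}^s\ell_jQ_X^{2(s-j)}R_j .
$$
This differential operator annihilates $f$, so $z^t$ divides $\widetilde R$, by \eqref{Rj}.
Furthermore, $\deg_XR\le2Sr$ and $\deg_zR\le2SE$.

Suppose that $Q$ does not divide $R$. Then the resultant of $Q$ and $R$ with respect to $X$
(or $R$ itself, if it is free of $X$) is a non-zero element of $K[z]$, of degree at most $4SrE<t$,
which belongs to the ideal $(Q,R)$. Substituting $f$ for $X$, we see that it is divisible by $z^t$.
This is absurd, hence $Q$ divides $R$.

Let $\varphi$ be a root of $Q$ in an algebraic closure of $K(z)$. The derivation $\vartheta$ extends to
this field, and its field of constants is $\overline K$. The computation leading to \eqref{Rj},
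with $\varphi$ in place of $f$, gives $R_j(\varphi,z)=Q_X(\varphi,z)^{2j}\vartheta^j\varphi$.
As $R(\varphi,z)=0$ and $Q_X(\varphi,z)\ne0$, we obtain $\prod_i(\vartheta-m_i)\varphi=0$.
The $s$ monomials $z^{m_i}$ form a basis of the solutions of this equation, so $\varphi$ lies in
$\overline K[z]$.

Consequently, $Q$ is a constant multiple of $\prod_\tau(X-\varphi^\tau)$, where $\varphi^\tau$ runs
through the $r$ conjugates of $\varphi$ under ${\rm Gal}(\overline K/K)$. Setting $X=0$, we find that
$\varphi$ is zero or has degree at most $E$. The polynomials $f-\varphi^\tau=(f-\varphi)^\tau$ have
the same order, whence $r\,\ord(f-\varphi)\ge t>rE$. Therefore $\varphi$ is the sum of the terms of
$f$ of degree at most $E$. In particular, it has coefficients in $K$ and $r=1$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec:3}

The constants $c_1,c_2,\ldots$ of this section are positive and effectively computable in terms of $K$
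and $\alpha$. We first treat the case where the exponents are multiples of a large integer $L$.

\begin{lemma}\label{aligned}
There is a constant $c_1$ with the following property. Let $d,S,D,L$ be positive integers and let
$f$ in $K[z]$ have at most $S$ non-zero terms. Assume that
\beq\label{Llarge}
L\ge c_1\bigl(d\,h(f)+dS+D\bigr).
\eeq
Put $\zeta=\alpha^L$ and $\omega=f(\zeta)$. Let $G$ in $K[X]$ be monic and irreducible, of degree at
most $d$ and of height at most $DL$. If $|\omega|\le1$ and
\beq\label{Gsmall}
|G(\omega)|\le\exp(-c_1\,dSDL),
\eeq
then $G(g(\zeta))=0$ for some truncation $g$ of $f$.
\end{lemma}

\begin{proof}
Let $C$ be the least even integer with $C\ge\max\{4,36\delta\eta/\lambda\}$, and set
$$
M=Cd,\qquad E=CD,\qquad t=5SME,\qquad u=|\zeta|=e^{-\lambda L}.
$$
If $c_1$ is large enough, then \eqref{Llarge} and \eqref{Gsmall} imply that
\beq\label{basic}
u\le e^{-4},\qquad L\ge\max\{M,\,2\log(2M)\},\qquad |G(\omega)|\le u^{2t}.
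\eeq
We proceed in three steps.

\smallskip
\noindent$\bullet$ {\it The auxiliary polynomial.}
We look for $P$ in $K[X,z]$ with $\deg_XP<M$, $\deg_zP<E$ and
\beq\label{vanish}
\ord P(f(z),z)\ge ME/2.
\eeq
This is a system of $ME/2$ linear equations in $ME$ unknowns. Its coefficients are coefficients of
$1,f,\ldots,f^{M-1}$, so they form a family of height at most $M(h(f)+\log S)$, by (H2).
It follows from (H4) that there is a non-zero solution with
$$
h(P)\le M(h(f)+\log S)+\log(ME)+c_K .
$$
Let $U$ be either $P$ or a factor of $P$ having a coefficient equal to $1$. By (H3) and (H2), we have
$$
h(U)\le h(P)+M+E,\qquad h\bigl(U(f(z),z)\bigr)\le h(U)+M(h(f)+\log S)+\log(ME).
$$
Both heights are thus at most $c_2(d\,h(f)+dS+D)$, where $c_2$ does not depend on $c_1$.
Taking $c_1$ large enough, we get from \eqref{Llarge} that
\beq\label{small}
\max\bigl\{h(U),\,h\bigl(U(f(z),z)\bigr)\bigr\}\le L\,\min\Bigl\{\frac12,\frac{\lambda}{4\delta}\Bigr\}.
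\eeq
Hence Lemma \ref{first} applies to $U(f(z),z)$, unless this polynomial is zero. It also applies to the
non-zero coefficients of $U$, viewed as a polynomial in $X$. In particular,
$U_\zeta(X):=U(X,\zeta)$ is not the zero polynomial. By (H2) and \eqref{small}, its height satisfies
\beq\label{spec}
h(U_\zeta)\le h(U)+EL\,h(\alpha)+\log E\le\eta EL .
\eeq

\smallskip
\noindent$\bullet$ {\it The polynomial $G$ divides $P_\zeta$.}
By \eqref{vanish} and Lemma \ref{first}, we have
$$
|P_\zeta(\omega)|\le u^{ME/2-1}<u^{ME/4},
$$
and $|G(\omega)|<u^{ME/4}$ holds as well, by \eqref{basic}. Assume that $G$ does not divide $P_\zeta$.
Then these polynomials are coprime. Put
$$
\Theta=\eta\,dEL+MDL+ML .
$$
Since $\log\bigl((M+d)!\bigr)\le2M\log(2M)\le ML$, we see from (H2) and \eqref{spec} that the resultant
of $G$ and $P_\zeta$ and all the minors of their Sylvester matrix have height at most $\Theta$.
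The resultant is non-zero and can be written $A_1G+A_2P_\zeta$, where $A_1$ and $A_2$ have together at
most $M+d$ coefficients, each of which is such a minor, up to sign. We evaluate this identity at
$\omega$. As $|\omega|\le1$ and $M+d\le e^{\Theta}$, it follows from (H1) that
$$
\max\{|G(\omega)|,|P_\zeta(\omega)|\}\ge e^{-3\delta\Theta}.
$$
If $P_\zeta$ is constant, the same inequality follows directly from (H1). However,
$\Theta\le3\eta MEL/C$, and our choice of $C$ gives $e^{-3\delta\Theta}\ge u^{ME/4}$.
This contradiction shows that $G$ divides $P_\zeta$.

\smallskip
\noindent$\bullet$ {\it Extrapolation.}
As $G$ is irreducible, $P$ has an irreducible factor $Q$ in $K[X,z]$ such that $G$ divides $Q_\zeta$.
We normalize $Q$ so that one of its coefficients is $1$. Since $Q_\zeta\ne0$, we have $\deg_XQ\ge1$.
Write $Q_\zeta=aGJ$, where $J$ is monic and $a$ is the leading coefficient of $Q_\zeta$.
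By \eqref{spec} and (H3), we have $h(a)\le\eta EL$ and $h(J)\le\eta EL+M$. Consequently,
$$
|aJ(\omega)|\le M\exp\bigl(\delta(2\eta EL+M)\bigr)\le\exp(4\delta\eta EL)\le u^{-ME}.
$$
Together with \eqref{basic}, this yields
$$
|Q(f(\zeta),\zeta)|\le u^{2t-ME}\le u^{t+1}.
$$
The lower bound in Lemma \ref{first} now shows that $\ord Q(f(z),z)\ge t>4SME$.
By Lemma \ref{zero}, $Q$ is a constant multiple of $X-g(z)$ for some truncation $g$ of $f$.
Thus $G$ divides $X-g(\zeta)$, and the lemma is proved.
\end{proof}

We turn to Proposition \ref{key}. Put $B=3+\lceil8c_1d\,h(\alpha)\rceil$. By Dirichlet's theorem on
simultaneous approximation, there are integers $q,m_1,\ldots,m_S$ such that
$$
1\le q\le B^S,\qquad\Bigl|\frac{qe_i}{n}-m_i\Bigr|\le\frac1B,\quad i=1,\ldots,S.
$$
Since $m_i$ is the integer nearest to $qe_i/n$, we have $0\le m_1\le\ldots\le m_S\le2q\sqrt n$.
If $c_0$ is large enough, then \eqref{hyp} implies that $q\le n$. Set
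$$
L=\lfloor n/q\rfloor,\qquad D=2q,\qquad r_i=e_i-m_iL .
$$
Then $n\le DL\le2n$ and
$$
|r_i|\le\frac{n}{qB}+m_i\le\frac{2L}{B}+2q\sqrt n .
$$
Consider the polynomial
$$
f(z)=\sum_{i=1}^Sb_i\alpha^{r_i}z^{m_i}.
$$
It has at most $S$ non-zero terms and satisfies $f(\alpha^L)=\omega_S$. Since the $m_i$ are
non-decreasing, the value at $\alpha^L$ of any truncation of $f$ is one of $\omega_0,\ldots,\omega_S$.
By (H2), applied to the families $(b_i)$, $(\alpha)$ and $(1/\alpha)$, we have
$$
h(f)\le H+2h(\alpha)\Bigl(\frac{2L}{B}+2q\sqrt n\Bigr)+\log S .
$$
In view of the choice of $B$, this gives
$$
c_1\bigl(d\,h(f)+dS+D\bigr)\le\frac L2+c_3\,dSq\,(H+\sqrt n).
$$
As $L\ge n/(2q)$, the right hand side is at most $L$ provided that
$$
4c_3\,dS\,B^{2S}(H+\sqrt n)\le n .
$$
Since $B\le c_4d$, this is a consequence of \eqref{hyp} when $c_0$ is large enough.
Thus \eqref{Llarge} holds, and $h(G)\le n\le DL$. No truncation of $f$ takes at $\alpha^L$ a value
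which is a root of $G$, so Lemma \ref{aligned} gives
$$
|G(\omega_S)|>\exp(-c_1dSDL)\ge\exp(-2c_1dSn).
$$
Taking $c_0\ge2c_1$, we obtain Proposition \ref{key}. \qed

\section{Proofs of Theorems \ref{main}, \ref{digits} and \ref{measure}}\label{sec:4}

In Theorems \ref{main} and \ref{measure} we have $h(a_k)=o(n_k)$. By (H1), the series \eqref{xi} converges and
\beq\label{tail}
\sum_{n_k\ge t}|a_k\alpha^{n_k}|\le e^{-\lambda t/2}\quad\hbox{for every large $t$.}
\eeq

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $K$ by $K(\xi)$, we assume that $\xi$ is in $K$. We may also assume that $\sigma\ge1/2$. Set
$$
\eps=\min\Bigl\{\frac{1-\sigma}{4c_0\log c_0},\ \frac{\lambda}{4c_0(\eta+1)}\Bigr\}.
$$
Let $N$ be large. We suppose that at most $(\log N)^2$ exponents $n_k$ lie below $N$, since otherwise
there is nothing to prove. Put $A=\lceil\log N\rceil$ and $S=\lceil\eps\log N\rceil$.
We claim that, for every integer $m$ with $\sqrt N\le m\le N/A$, the interval $[m,Am)$ contains more
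than $S$ exponents.

Assume that this fails for some $m$, and write
$$
x=\sum_{n_k<m}a_k\alpha^{n_k},\qquad\omega=\sum_{m\le n_k<Am}a_k\alpha^{n_k},\qquad G(X)=X-(\xi-x).
$$
Adding terms with zero coefficients if necessary, we view $\omega$ as a sum of exactly $S$ terms.
We check the hypotheses of Proposition \ref{key} with $d=1$ and $n=\lfloor(\eta+1)m\rfloor$.
By (H2), we have
$$
h(G)\le m\,h(\alpha)+O\bigl(m^\sigma(\log N)^2\bigr)\le n .
$$
The exponents in $\omega$ are less than $Am\le n^{3/2}$, and its coefficients form a family of height
$H=O\bigl(m^\sigma(\log N)^2\bigr)$. Since $N\le m^2$, the choice of $\eps$ gives
$c_0^{c_0S}=O(m^{(1-\sigma)/2})$, so \eqref{hyp} is satisfied. By \eqref{tail}, we have $|\omega|\le1$.
Lastly, if a partial sum of $\omega$ were a root of $G$, then $\xi$ would be equal to a partial sum of
\eqref{xi} which includes every term with $n_k<m$. This is excluded when $N$ is large.

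Proposition \ref{key} and \eqref{tail} now give
$$
\exp\bigl(-c_0S(\eta+1)m\bigr)<|G(\omega)|=|\xi-x-\omega|\le\exp(-\lambda Am/2).
$$
This contradicts the inequality $c_0\eps(\eta+1)\le\lambda/4$ when $N$ is large, and our claim follows.

We apply the claim to the integers $m=\lceil\sqrt N\rceil A^j$, with $j\ge0$ and $m\le N/A$.
The corresponding intervals are disjoint and contained in $[1,N]$, and there are at least
$(\log N)/(3\log\log N)$ of them. Hence \eqref{count} holds with $c=\eps/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{trans}]
As $n_{k+1}-n_k$ tends to infinity, the first term of a remote tail of the series is larger in absolute
value than the sum of the others. Thus only finitely many tails vanish. If the sum were algebraic,
then \eqref{count} with $N=n_k$ would give $k\ge c(\log n_k)^2/\log\log n_k$ for every large $k$.
This implies that $(\log n_k)^2=O(k\log k)$, contrary to our assumption.
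\end{proof}

\begin{proof}[Proof of Theorem \ref{digits}]
Put $\alpha=1/\beta$, $K=\Q(\beta)$ and $n_0=0$. We call $\sum_{j\ge1}y_j\alpha^j$ the value of an
infinite word $y_1y_2\ldots$ For $s\ge0$, the value of $x_{s+1}x_{s+2}\ldots$ is $T^s(\xi)$.

Let $p_k$ be the given period of $U_k$ (we take $p_1=|U_1|$), and let $V_k$ be the prefix of $U_k$ of
length $p_k$. Denote by $v_k$ the value of the word $V_kV_k\ldots$, and by $v'_k$ the value of the
word obtained from it by deleting its prefix $U_k$. Each of these numbers is the quotient by
$1-\alpha^{p_k}$ of a polynomial in $\alpha$ of degree at most $p_k$ with bounded integer coefficients.
Thus $v_k$ and $v'_k$ are bounded elements of $K$ of height $O(p_k)$. Moreover,
$$
\sum_{n_{k-1}<j\le n_k}x_j\alpha^j=v_k\alpha^{n_{k-1}}-v'_k\alpha^{n_k}.
$$
Summing these identities and setting $a_k=v_{k+1}-v'_k$, we get
$$
\xi-v_1=\sum_{k\ge1}a_k\alpha^{n_k},\qquad h(a_k)=O(n_k^\sigma),
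$$
and, for $k\ge1$,
$$
\xi-v_1-\sum_{i\le k}a_i\alpha^{n_i}=\alpha^{n_k}\bigl(T^{n_k}(\xi)-v_{k+1}\bigr).
$$
Suppose that $T^{n_k}(\xi)=v_{k+1}$. These two numbers are the values of words which begin with
$V_{k+1}$. Deleting this common prefix, we obtain $T^{n_k+p_{k+1}}(\xi)=v_{k+1}=T^{n_k}(\xi)$, so that the
expansion of $\xi$ is ultimately periodic, a contradiction. Hence Theorem \ref{main} applies to
$\xi-v_1$ and gives \eqref{count}.

For the last assertion, we take for the $U_k$ the maximal runs of equal digits. They have period $1$,
and the $n_k$ are exactly the digit changes. Each digit change involves a non-zero digit, and each
digit is involved in at most two changes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Fix $d\ge1$ and put $W=C_1d\log(2d)$ and $S=2+\lfloor\log(dW)/\log\rho\rfloor$. We choose $C_1\ge2$,
depending only on $K$, $\alpha$ and $\rho$, so large that
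\beq\label{W}
\lambda W/2\ge c_0dS(\eta+3)+\delta+2 .
\eeq
This is possible because $S$ is at most a constant, depending on $\rho$, times $\log(2d)+\log C_1$.
We first show that there exists $m_0$, which may depend on $d$ and on the series, such that
\beq\label{claim}
|G(\xi)|\ge\exp(-2\lambda\rho'Wm)
\eeq
for every monic irreducible $G$ in $K[X]$ of degree at most $d$ and every real $m\ge\max\{h(G),m_0\}$.

In what follows, $m$ is large. Write
$$
x=\sum_{n_k<m/d}a_k\alpha^{n_k},\qquad\omega=\sum_{m/d\le n_k<Wm}a_k\alpha^{n_k},\qquad G^*(X)=G(x+X).
$$
The second sum has at most $S$ terms, and we pad it with zero terms as before.
Since the exponents grow geometrically, the sum of the $h(a_k)$ over $n_k<Wm$ is $o(m)$. Hence
$h(x)\le\eta m/d$ and, by (H2),
$$
h(G^*)\le h(G)+d\,h(x)+(d+1)\log2\le(\eta+2)m .
$$
Put $n=\lceil(\eta+2)m\rceil$. The polynomial $G^*$ is monic and irreducible, we have $|\omega|\le1$
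and $Wm\le n^{3/2}$, and \eqref{hyp} holds, because $d$ and $S$ are fixed and $H=o(m)$.
We distinguish two cases.

\smallskip
\noindent$\bullet$ Assume that no partial sum of $\omega$ is a root of $G^*$. Proposition \ref{key} gives
$$
|G(x+\omega)|>\exp\bigl(-c_0dS(\eta+3)m\bigr).
$$
The numbers $\xi$ and $x+\omega$ are bounded independently of $m$, so (H1) and \eqref{tail} give
$$
|G(\xi)-G(x+\omega)|\le\exp\bigl((\delta+1)m-\lambda Wm/2\bigr).
$$
By \eqref{W}, the first of these two bounds is at least $e^m$ times the second one. It follows that
$|G(\xi)|\ge\exp(-\lambda Wm/2)$, which implies \eqref{claim}.

\smallskip
\noindent$\bullet$ Assume that a partial sum of $\omega$ is a root of $G^*$. Then $G$ has a root in $K$,
so it is linear, and
$$
G(\xi)=\sum_{k\ge l}a_k\alpha^{n_k}
$$
for some $l$ with $m/d\le n_l\le\rho'Wm$. By (H1), we have $|a_k\alpha^{n_k}|=\exp(-(\lambda+o(1))n_k)$.
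As $n_{k+1}\ge\rho n_k$, the first term dominates and $|G(\xi)|\ge\exp(-2\lambda n_l)$.
Again, \eqref{claim} holds.

\smallskip
Now let $F$ in $\Z[X]$ be non-zero and of degree at most $d$. Write $F=aG_1\cdots G_r$, where $a$ is
its leading coefficient and the $G_i$ are monic and irreducible in $K[X]$. We have $|a|\ge1/H(F)$ and,
by (H3), $\sum_ih(G_i)\le\log H(F)+d$. Applying \eqref{claim} to $G_i$ with $m=h(G_i)+m_0$, we obtain
$$
|F(\xi)|\ge H(F)^{-1-2\lambda\rho'W}\exp\bigl(-2\lambda\rho'Wd(1+m_0)\bigr).
$$
Since $d$ is arbitrary, $\xi$ is transcendental, and $w_d(\xi)\le1+2\lambda\rho'C_1d\log(2d)$.
\end{proof}

\section{Final discussion}\label{sec:5}

The problem recalled at the beginning of the paper is not solved completely here.
One expects $\sum\alpha^{n_k}$ to be transcendental as soon as $n_k/k$ tends to infinity, at least when
$\alpha$ is real and positive, and we are very far from this. Our results say nothing about
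$\sum(2/3)^{k^3}$, nor about exponents of the size of $\exp(\sqrt k)$.

The square of the logarithm in \eqref{count} comes from Dirichlet's theorem. Each term of $\omega$
costs a constant factor in the upper bound for $q$, while $L$ is about $n/q$ and has to remain large.
Thus we can handle only a constant times $\log n$ terms at once.

The factor $\log\log N$ in \eqref{count} and the factor $\log(2d)$ in Theorem \ref{measure} have a
common origin, namely the factor $S$ in Lemma \ref{zero}. It forces us to work on intervals
$[m,Am)$ where $A$ is at least proportional to the number of terms. This factor cannot be removed
from the lemma in general: if $f$ is the sum of the first $S$ terms of the Taylor series of
$\sqrt{1+4z}$ and $Q=X^2-1-4z$, then $Q(f(z),z)$ vanishes to order $S$. We do not know whether
\eqref{count} holds with $(\log N)^2$ on the right hand side, nor whether all the numbers in
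Theorem \ref{measure} satisfy $w_d(\xi)=O(d)$, that is, are $S$-numbers in Mahler's classification.

\end{document}
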